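\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Invariant basins with prescribed orbit space for maps of $\C^2$ tangent to the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
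We construct a family of polynomial maps of $\C^2$ tangent to the identity, depending on three real parameters, in which every translation invariant domain with pseudoconvex Runge quotient is the range of the Fatou coordinates of an invariant parabolic basin. There is a family of automorphisms with the same property. In particular, an invariant parabolic basin of an automorphism of $\C^2$ can be biholomorphic to the ball, and the map can act on it as any automorphism of the ball without fixed points.
\end{abstract}
\maketitle

\section*{Introduction}
This paper concerns the dynamics inside the attracting domains of a holomorphic map $F$ of $\C^2$ tangent to the identity at the origin. A \emph{parabolic basin} is a Fatou component $\Omega$ with $F(\Omega)=\Omega$ and $0\in\partial\Omega$ on which the iterates converge to $0$. The other definitions are in \S\ref{prelim}.

For a rational map of one variable, the Fatou coordinate maps each parabolic basin onto $\C$, so the space of orbits is always $\C^*$. We show that there is no such rigidity in two variables. Let $\varpi(t,S):=(e^{2\pi it},S)$. We call a connected open set $D\subset\C^2$ a \emph{model domain} if it is the preimage under $\varpi$ of a pseudoconvex Runge domain in $\C^*\times\C$.

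\begin{thmA}
There is a real analytic family $(F_\lambda)$ of polynomial maps of $\C^2$, parametrized by an open subset of $\R^3$, tangent to the identity at the origin and extending to endomorphisms of $\p^2$, with the following property. For every model domain $D$ there is a dense set of $\lambda$ for which $F_\lambda$ has a parabolic basin $\Omega$ and a holomorphic map $\chi$ from $\Omega$ onto $D$ such that
$$\chi\circ F_\lambda=\chi+(1,0),$$
and $\chi(q)=\chi(q')$ if and only if $F_\lambda^j(q)=F_\lambda^j(q')$ for some $j\geq0$.
\end{thmA}

Thus the space of grand orbits in $\Omega$ is the prescribed domain $\varpi(D)$. For automorphisms, the basin itself is prescribed.

\begin{thmB}
There is a real analytic family $(F_\lambda)$ of automorphisms of $\C^2$, parametrized by an open subset of $\R^3$ and tangent to the identity at the origin, with the following property. For every model domain $D$ there is a dense set of $\lambda$ for which $F_\lambda$ has a parabolic basin on which it is biholomorphically conjugate to the translation $(t,S)\mapsto(t+1,S)$ of $D$.
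\end{thmB}

\begin{corC}
Every automorphism of the unit ball of $\C^2$ without fixed points in the ball is biholomorphically conjugate to the restriction of an automorphism of $\C^2$ tangent to the identity to a parabolic basin. The bidisc also occurs as a parabolic basin.
\end{corC}

The attracting domains of automorphisms found by Weickert \cite{W}, Hakim \cite{H}, Vivas \cite{V} and Lapan \cite{L} are Fatou--Bieberbach domains, and the one found by Bracci, Raissy and Stens\o nes \cite{BRS} is biholomorphic to $\C\times\C^*$. It is asked in \cite{BBP,R1,R2} whether an invariant attracting Fatou component of an automorphism of $\C^2$ must be of one of these two types. Theorem B shows that such a component need not even contain an entire curve. To our knowledge, no Kobayashi hyperbolic example was known. \\

Our maps are very close to the time-one map of an explicit vector field, which we introduce and integrate in \S1. Its trajectories make long flights, each ending near a fixed characteristic direction. In \S2 we use the parameter to bring chosen flights very close to this direction. There the map differs from the flow by a small periodic term, which we compute in \S3. In \S4 we construct Fatou coordinates and show that each close passage acts on them as a shear, with a coefficient of our choice. In \S5 we compose shears to expel a given point from the basin while hardly moving a given compact set. The theorems follow in \S6.

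\section{Preliminaries}\label{prelim}
A holomorphic map $F$ of $\C^2$ is \emph{tangent to the identity} at the origin if $F(0)=0$ and $F'(0)=\Id$. Its \emph{Fatou set} is the largest open set on which the iterates form a normal family of maps into $\p^2$, and the components of this set are the \emph{Fatou components}. A domain in $\C^*\times\C$ is \emph{pseudoconvex and Runge} if it is exhausted by compact sets that are holomorphically convex in $\C^*\times\C$. For $p\in\C^2$ and $j\in\Z$ we write $p+j$ for $p+(j,0)$. \\

The orbits in \cite{H,L,V,W} converge along a characteristic direction; see \cite{Lo} for a recent survey. Domains in which the direction does not converge are studied in \cite{AB,B2}. For polynomial automorphisms of $\C^2$, invariant attracting components are biholomorphic to $\C^2$ \cite{LP,U}. Bounded \emph{wandering} components of automorphisms were constructed by Boc Thaler \cite{B1}, by approximation on disjoint sets that tend to infinity. That freedom is not available here. Our components are invariant, all late iterates of a compact set are governed by one germ, and only three real numbers are varied.

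We borrow several ideas. The description of a homogeneous vector field by the geodesics of an affine surface is due to Abate and Tovena \cite{AT}, and Buff and Raissy \cite{BR} used closed geodesics to produce spiralling domains. Our flights are a case of delayed loss of stability, and Lemma~\ref{slow} follows Neishtadt's method \cite{N}. The coefficient in Lemma~\ref{vertex} is an invariant of \'Ecalle--Voronin type. Long sequences of passages near a parabolic point are composed in \cite{ABDPR}. Bounding a Fatou component by expelling points near its intended boundary is done in \cite{B1}. We also need the following results of Anders\'en--Lempert theory \cite{An,AL}; see \cite[Chapter~4]{F}.

\begin{thm}\label{AL}
\begin{enumerate}
\item A homogeneous polynomial vector field on $\C^2$ is a finite sum of complete homogeneous polynomial vector fields of the same degree.
\item A biholomorphism from a ball onto a Runge domain in $\C^2$ is a locally uniform limit of automorphisms.
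\item Suppose that a vector field lies in the closed Lie algebra generated by a set of complete holomorphic vector fields. Then its time-one map is a uniform limit of compositions of their flows, on every compact set on which it is defined.
\end{enumerate}
\end{thm}

Fix $\psi>0$ with $\psi/\pi$ irrational. It will be required to be smaller than some absolute constants. The parameter $\lambda=(\Lambda,\beta)$ ranges over a small neighborhood of a point $\lambda_0\in(1000,1001)\times\C$. Put
$$\kappa:=\frac{e^{-i\psi}}{\Lambda},\qquad a:=1-\frac{\psi}{2\pi}+i\frac{\log\Lambda}{2\pi},\qquad \mu:=\frac{\Lambda-\kappa}{\Lambda+\kappa},\qquad \nu:=\re\frac1a .$$
Then $e^{2\pi ia}=\kappa$, $\frac25<\nu<\frac12$, $|\mu-1|<10^{-5}$ and $0<\im\mu<\psi$. The constants implied by $O$, $\lesssim$ and $\asymp$ are uniform in $\lambda$. They may depend on $\psi$ unless they are called absolute. Our vector field is
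\begin{equation}\label{X}
X:=\frac{\big(2\pi ia\,y-\mu x(x-y)\big)(x\partial_x+y\partial_y)+2\pi i\,y(x-y)\partial_y}{1+\beta_1(x-y)},
\end{equation}
where $\beta_1$ is specified below. With $w:=y/x$ and $u:=1-w$, the numerator becomes
\begin{equation}\label{xw}
\dot x=2\pi ia\,x^2w-\mu x^3u,\qquad \dot w=2\pi i\,xwu .
\end{equation}

Let $P:=1/(1-\kappa)$, so that $\im P<0$ and $P-1=\kappa P$. Let $\Delta$ be the triangle with vertices $0,1,P$, and let $\Pi:=\{0\leq\re\sigma\leq1,\ \im\sigma\geq0\}\cup\Delta$. Glue the vertical sides of $\Pi$ by translation, and glue $[1,P]$ to $[0,P]$ by $\sigma\mapsto(\sigma-1)/\kappa$.

\begin{lem}
With the point $i\infty$ added, the glued surface is a Riemann sphere. If $w$ is the coordinate that takes the values $0,1,\infty$ at $\sigma=i\infty,0,P$, then
$$d\sigma=u^{a-1}\frac{dw}{2\pi iw},$$
where $u^a=1$ at $i\infty$.
\end{lem}
\begin{proof}
The surface is a topological sphere. The functions $e^{2\pi i\sigma}$, $\sigma^{1/a}$ and $(\sigma-P)^{1/(1-a)}$ are local coordinates at the three points. The gluing maps are affine, so $\sigma''(w)/\sigma'(w)$ is a rational function. It vanishes at infinity and its only poles are simple ones at $0$ and $1$, with residues $-1$ and $a-1$. The constant is determined by the period at $w=0$.
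\end{proof}

Let $H_1$ be the primitive of $u^{-a}dw/(2\pi iw)$ that has the form $u^{1-a}\cdot(\text{holomorphic})$ at $w=1$. The form $H_1d\sigma$ is holomorphic at $w=1$, and we let $H$ be its primitive that vanishes there. We take these germs, and the germ of $\log w$ that vanishes at $w=1$, at the corner $\sigma=0$ and continue them as functions of $\sigma$. Define
\begin{equation}\label{tauT}
T:=\frac1{xu^a}-\mu H_1,\qquad \tau:=T\sigma+h(\sigma),\qquad\text{where }h:=\mu H+\beta_1\frac{\log w}{2\pi i}.
\end{equation}
Under \eqref{xw} we have $\dot\sigma=xu^a$, and both $1/(xu^a)$ and $\mu H_1$ have derivative $\mu xu^{1-a}$. Hence
$$XT=0\qquad\text{and}\qquad X\tau=1.$$

We call the integers $\sigma\in\Z$ \emph{vertices}. In the upper half-plane $w$ and $u^a$ have period $1$. Since $dH_1/d\sigma=u^{1-2a}$ tends to $1$ at $i\infty$, we have $H_1(\sigma+1)=H_1(\sigma)+1$, and so $H(\sigma+1)=H(\sigma)+\sigma+\beta_0$. The constant $\beta_0$ depends holomorphically on $a$. We set $\beta_1:=\beta+\mu/2-\mu\beta_0$. Replacing $\sigma$ by $\sigma-1$ in \eqref{tauT} then gives the coordinates at the next vertex:
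\begin{equation}\label{step}
(\tau,T)\mapsto\left(\tau-T-\beta-\tfrac\mu2,\ T+\mu\right).
\end{equation}
A path that passes below a vertex meets the glued side that starts there. Crossing this side divides $\sigma$ and $u^a$ by $\kappa$, multiplies $H_1$ by $\kappa$ and preserves $h$. We call this a \emph{turn}. Its effect is
\begin{equation}\label{turn}
(\tau,T)\mapsto(\tau,\kappa T).
\end{equation}

\section{Itineraries}
Along a real trajectory of $X$ with $T$ large and nearly real, $\sigma\approx\tau/T$ moves on a straight line. It passes above a vertex when $\im\tau>0$. The trajectories we use pass above $M_n-1$ vertices, pass below the next one, turn, and start again. We call this the $n$-th \emph{flight}. In this section we study only the recursion given by \eqref{step} and \eqref{turn}.

Fix a large $T_*>0$. Given $\lambda$ and a sequence of positive integers $M=(M_n)$, put $\tau_0:=0$, $T_0:=T_*/(\Lambda+\kappa)$ and
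\begin{equation}\label{rec}
\tau_n(m):=\tau_n-m(\kappa T_n+\beta)-\tfrac12\mu m^2,\qquad \tau_{n+1}:=\tau_n(M_n),\qquad T_{n+1}:=\kappa T_n+\mu M_n .
\end{equation}
Let $m_n$ be the largest real root of $m\mapsto\im\tau_n(m)$. It depends only on $\lambda$ and $M_0,\ldots,M_{n-1}$.

\begin{Def}
The pair $(\lambda,M)$ is an \emph{itinerary} if $|M_n-m_n|\leq2$ for all $n$.
\begin{itemize}
\item Flight $n$ is \emph{clear} if $M_n=\lceil m_n\rceil$ and $\dist(m_n,\Z)\geq\Lambda^{-n/2}$.
\item Put $\tau_n^+:=\tau_n(M_n-1)$ and $\tau_n^-:=\tau_n(M_n)$. Flight $n$ is \emph{special}, with sign $\pm$, if $1\leq\pm\im\tau_n^\pm\leq n^4$. The vertex $M_n-1$, respectively $M_n$, is then called special.
\item The itinerary is \emph{safe} if $\sup|M_n-m_n|<\frac32$ and, for all large $n$, $M_n=\lceil m_n\rceil$ and $\dist(m_n,\Z)\geq\frac19$.
\end{itemize}
\end{Def}

From now on, implied constants are also uniform in the itinerary.

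\begin{lem}\label{growth}
If $T_*$ is large, then every itinerary satisfies
\begin{equation}\label{size}
m_n=M_*\Lambda^n+O(1),\qquad T_n=\frac{m_n}{\Lambda+\kappa}+O(1),
\end{equation}
where $M_*=T_*+O(1)$. With $M$ held fixed, $\partial\tau_n(m)/\partial\lambda=O(\Lambda^{2n})$ for $0\leq m\leq M_n$, and
\begin{equation}\label{der}
\frac{\partial m_n}{\partial\Lambda}=(\gamma_1+o(1))m_n,\qquad \frac{\partial m_n}{\partial\im\beta}=-\gamma_2+o(1)
\end{equation}
uniformly as $n\to\infty$, where $\gamma_1,\gamma_2$ are positive continuous functions of $\Lambda$. Every finite sequence with $|M_k-m_k|\leq2$ extends to an itinerary.
\end{lem}
\begin{proof}
Consider the real linear map $\mathcal L(T):=\kappa T-2\mu\im(\kappa T)/\im\mu$. Since $\im\mu=-2\im\frac{\kappa}{\Lambda+\kappa}$, the vector $1/(\Lambda+\kappa)$ is an eigenvector with eigenvalue $\Lambda$. The determinant is $-|\kappa|^2$, so the other eigenvalue is $-\Lambda^{-3}$. Suppose that $T_n$ is large and close in direction to the first eigenvector. The condition $|M_{n-1}-m_{n-1}|\leq2$ gives $\im\tau_n=O(T_n)$, so $m_n$ exists and equals $-2\im(\kappa T_n)/\im\mu+O(1)$. Thus $T_{n+1}=\mathcal L(T_n)+O(1)$. This proves \eqref{size} and the last assertion by induction.

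Now vary $\Lambda$ to $\Lambda'$, with corresponding $\kappa',\mu',T_k'$, and keep $M$ fixed. We have $\kappa'T_k'=\kappa'^{k+1}T_0'+\mu'\sum_{j=1}^k\kappa'^jM_{k-j}$ and $M_{k-j}=\Lambda^{-j}M_k+O(1)$. Therefore
$$\kappa'T_k'+\beta+\tfrac12\mu'M_k=\frac{M_k}2\cdot\frac{\Lambda'-\kappa'}{\Lambda'+\kappa'}\cdot\frac{\Lambda+\kappa'}{\Lambda-\kappa'}+O(1),$$
and the error term has bounded derivative. Differentiating at $\Lambda'=\Lambda$ and summing in \eqref{rec}, we find at $m=m_n$ that
$$\frac{\partial\tau_n(m)}{\partial\Lambda}=-\frac{\kappa}{\Lambda^2-\kappa^2}\sum_{k\leq n}m_k^2+O(m_n),\qquad \frac{\partial\tau_n(m)}{\partial\beta}=-m-\sum_{k<n}M_k .$$
The same computation bounds the derivatives for other $m$. The number $-\kappa/(\Lambda^2-\kappa^2)$ has positive imaginary part. The slope of $\im\tau_n(m)$ at $m_n$ is $-\im T_{n+1}+O(1)$, which is asymptotic to a negative multiple of $m_n$. Implicit differentiation gives \eqref{der}.
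\end{proof}

Adding $(t,S)$ to $(\tau_0,T_0)$ adds $(t-c_nS,\kappa^{n+1}S)$ to $(\tau_{n+1},T_{n+1})$, where
\begin{equation}\label{cn}
c_n:=\sum_{k\leq n}M_k\kappa^{k+1}=c_*+\rho e^{-in\psi}+O(\Lambda^{-n}),\qquad \rho=\frac{M_*\kappa}{1-e^{i\psi}} .
\end{equation}
The constants were chosen for the sake of this formula. The flights last longer and longer, yet the time lag $t-c_nS$ between nearby trajectories stays bounded, and it continues to depend on $S$. The sequence $(c_n)$ accumulates on the whole circle $|c-c_*|=|\rho|$, which we call the \emph{circle} of the itinerary. We have $c_n=O(1)$ and $|\rho|\geq\rho_0$ for a constant $\rho_0>0$.

The next lemma makes one late flight special and keeps the others clear.

\begin{lem}\label{steer}
Let $(\lambda,M)$ be an itinerary with $\sup|M_k-m_k|\leq\frac32$, and let $n$ be large. Choose a sign and $\tau^*\in\C$ with $n\leq\pm\im\tau^*\leq n^4/2$. Then there is an itinerary $(\lambda',M')$ such that:
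\begin{enumerate}
\item $|\lambda'-\lambda|\leq\Lambda^{-n/5}$, and for $k<n$ we have $M_k'=M_k$ and $|m_k'-m_k|\leq2\Lambda^{k-n}+\Lambda^{-n/5}$;
\item flight $n$ is special with the chosen sign, and $\tau_n^\pm\equiv\tau^*\pmod\Z$;
\item for $k>n$ we have $M_k'=\lceil m_k'\rceil$ and $\dist(m_k',\Z)\geq\Lambda^{-n/3}$, and this distance is at least $\frac19$ for $k\geq2n$.
\end{enumerate}
Moreover, $\Lambda'$ and $M'$ do not depend on $\tau^*$, and $\beta'$ varies with $\tau^*$ by $O(n^4\Lambda^{-n})$. The lower bound required of $n$ is locally uniform in $\lambda$ and independent of $M$.
\end{lem}
\begin{proof}
We keep $M_k$ fixed for $k<n$. First vary $\Lambda$ until $m_n$ reaches the nearest integer $\bar m$. By \eqref{der}, this moves $\Lambda$ by $O(\Lambda^{-n})$ and moves $m_k$ by at most $2\Lambda^{k-n}+O(\Lambda^{-n/2})$, so Lemma~\ref{growth} applies throughout. Put $M_n':=\bar m+1$ for the sign $+$, and $M_n':=\bar m$ for the sign $-$.

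Next we move along the curve $m_n=\bar m$, letting $\im\beta$ run through an interval $I_{n+1}$ of length $\Lambda^{-n/4}$. By \eqref{der}, $m_k$ has bounded speed for $k<n$. For $k>n$, on a subinterval where $M_{n+1}',\ldots,M_{k-1}'$ have been chosen, its speed is
$$\gamma_2\left(\frac{m_k}{m_n}-1\right)(1+o(1)).$$
So $m_{k+1}$ moves at least $\Lambda/2$ times as fast as $m_k$. Given $I_k$, let $l_k$ be the smaller of $1$ and the length of $m_k(I_k)$. Choose a closed interval $I_{k+1}\subset I_k$ whose image under $m_k$ has length $l_k/4$ and lies at distance at least $l_k/8$ from $\Z$. Let $M_k'$ be the value of $\lceil m_k\rceil$ on it. Then $l_{k+1}\geq\min\{1,\Lambda^{1/2}l_k\}$. Since $l_{n+1}\gtrsim\Lambda^{-n/4}$, we get $l_k=1$ for $k\geq2n$. Take a parameter in $\bigcap I_k$.

At this parameter $\im\tau_n^\pm=0$. Since $\tau_n^\pm$ is an affine function of $\beta$ whose slope has modulus $\asymp\Lambda^n$, we obtain (2) by changing $\beta$ by $O(n^4\Lambda^{-n})$. By \eqref{der}, this changes every $m_k$ by $O(n^4\Lambda^{-n})$, so (1) and (3) hold.
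\end{proof}

Starting from $M_k=\lceil m_k\rceil$, we see that the parameters of safe itineraries are dense.

\begin{rem}\label{mod}
A \emph{modification} of a safe itinerary $(\lambda,M)$ is the result of applying Lemma~\ref{steer} successively at indices $n_1<\cdots<n_\ell$ with $n_{i+1}\geq20n_i$. If $n_1$ is large, the modification is safe and its flights $n_i$ are special. All its other flights are clear, beyond an index that depends only on $(\lambda,M)$. The steps after the $i$-th change the parameter by $O(\Lambda^{-3n_i})$, and hence change $\tau_{n_i}^\pm$ by $O(\Lambda^{-n_i})$. The $i$-th and later steps change $c_{n_i-1}$ and $c_{n_i}$ by $O(\Lambda^{-n_i/6})$. By \eqref{cn}, the circle of the modification tends to that of $(\lambda,M)$ as $n_1\to\infty$.
\end{rem}

\section{Passage Near a Vertex}
Put $N:=2000$. Let $\B$ be a ball about the origin so small that $\exp X$ is defined and injective on $4\B$, with strongly convex image. We consider maps
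\begin{equation}\label{jet}
F=\exp X+O\big(|(x,y)|^N\big).
\end{equation}
Near $(x,u)=(0,0)$ the functions $Tu^a=1/x+O(u)$ and $\tau=-(1+O(u))/(2\pi iax)$ are single-valued. Let
$$v:=u\,(Tu^a)^{-1/a},$$
which is a branch of $T^{-1/a}$. Then $1/\tau$ and $v\tau^{1/a}$ are holomorphic coordinates at $(x,u)=(0,0)$. Since $\nu<1$, we can fix $d_0\geq1$ so large that $(\tau,v)$ are coordinates on the parts of $\B$ given by
$$\mathcal V^\pm:=\{\pm\im\tau>d_0,\ |v|<1/|\tau|\}.$$
We fix a branch of $v$ on each. In these coordinates $F(\tau,v)=(\tau+1,v)+\omega(\tau,v)$, and the Schwarz lemma gives
\begin{equation}\label{norm}
\|\omega\|:=\sup_{\mathcal V^\pm}|\tau|^{N-2}|\omega|\lesssim\sup_{2\B}|F-\exp X|
\end{equation}
when the right side is small.

\begin{lem}\label{vertex}
There are $\delta>0$ and bounded holomorphic functions $\mathbf b^\pm(\omega)\in\C^2$ on the ball $\|\omega\|<\delta$ with the following property. Let $R$ be a large power of $2$, let $|\re\tau|\leq1$, $4\log R\leq\pm\im\tau\leq R/2$ and $|v|\leq R^{-2}$, and put $\theta:=e^{\pm2\pi i\tau}$. Then the first $2R$ iterates of $(\tau-R,v)$ lie in $\mathcal V^\pm$, and
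$$F^{2R}(\tau-R,v)=(\tau+R,v)+\theta\Big(\mathbf b^\pm+O\big(R^{-1}+R^{40}(|\theta|+|v|)\big)\Big)+O(R^{3-N}).$$
Furthermore,
\begin{equation}\label{lin}
\mathbf b^\pm(\omega)=\int_{\pm\im\tau=d_0+1}\omega(\tau,0)e^{\mp2\pi i\tau}d\tau+O(\|\omega\|^2).
\end{equation}
\end{lem}
\begin{proof}
We treat the sign $+$. Let $\mathcal V':=\{\im\tau>d_0+1,\ |v|<1/(2|\tau|)\}$. Near $\mathcal V'$ the derivative of $\omega$ is $O(\delta|\tau|^{3-N})$, which is summable along orbits. So the iterates of $F$ have bounded derivatives near any orbit segment in $\mathcal V'$. Put $d_R:=d_0+2+2\log_2R$, so that $e^{2\pi d_R}=O(R^{19})$, and let
$$E_R(\tau,v):=F^{2R}(\tau-R,v)-(\tau+R,v).$$
Call $R$ \emph{good} if, whenever $|\re\tau|\leq2$, $d_R\leq\im\tau\leq R$ and $|v|\leq R^{-2}$, the first $2R$ iterates of $(\tau-R,v)$ lie in $\mathcal V'$ and $|E_R|\leq R^{-2}$.

Suppose that $R$ is good. From $F^{2R}\circ F=F\circ F^{2R}$ we get $E_R(\tau+1,v)-E_R(\tau,v)=O(R^{2-N})$. Also $E_R=O(R^{3-N})$ for $\im\tau\geq R/3$. Let $|\re\tau|\leq1$ and $d_R+1\leq\im\tau\leq R/2$, and put $z:=e^{2\pi i(\tau-\zeta)}$. Integrate $E_R(\zeta,v)\frac{z}{1-z}\,d\zeta$ around the rectangle $|\re(\zeta-\tau)|\leq\frac12$, $d_R\leq\im\zeta\leq R$. The kernel is periodic, and it is bounded on the top and on the vertical sides. Hence
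\begin{equation}\label{cauchy}
E_R(\tau,v)=\int_{\text{bottom}}E_R(\zeta,v)\frac{z}{1-z}\,d\zeta+O(R^{3-N}).
\end{equation}
If $R$ exceeds a constant $R_0$, this gives $|E_R|\leq R^{-2}/100$ when $\im\tau\geq d_R+\frac32$.

It follows that $2R$ is good. Indeed, the parts of an orbit with $|\tau|\geq R/3$ contribute an error $O(R^{3-N})$. If the height of the orbit is below $R/3$, we apply the last estimate from the moment its real part is within $1$ of $-R$; here we use $d_{2R}=d_R+2$. If $\delta$ is small, the first power of $2$ above $R_0$ is good, and so all later ones are good.

Let $\mathbf b_R(v):=\int E_R(\zeta,v)e^{-2\pi i\zeta}d\zeta$, integrated over $[-\frac12,\frac12]+id_R$. By \eqref{cauchy},
$$E_R=\mathbf b_R(v)\theta+O(R^{38}|\theta|^2)+O(R^{3-N}).$$
The Schwarz lemma gives $\mathbf b_R(v)-\mathbf b_R(0)=O(R^{19}|v|)$. At height $d_{2R}$ we have $E_{2R}(\zeta,0)-E_R(\zeta,0)=O(R^{3-N})$. Shifting the contour, we get $\mathbf b_{2R}(0)-\mathbf b_R(0)=O(R^{22-N})$. So $\mathbf b_R(0)$ converges, uniformly in $\omega$, to a bounded holomorphic function $\mathbf b^+$, and the expansion follows. The differential of $E_R(\zeta,0)$ at $\omega=0$ is $\sum_{j=-R}^{R-1}\omega(\zeta+j,0)$. Integrating this and letting $R\to\infty$ gives \eqref{lin}.
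\end{proof}

Let $b^\pm$ be the second component of $\mathbf b^\pm$. We can now define our families.

\begin{lem}\label{family}
For $\lambda$ near $\lambda_0$ there is a real analytic family of proper holomorphic maps $F=F_\lambda$ of $\C^2$ that are injective on $\B$ and satisfy \eqref{jet}, such that $\|\omega\|<\delta$ and $b^\pm$ are nowhere vanishing real analytic functions of $\lambda$. The maps can be chosen to be automorphisms, or to be polynomial maps that extend to endomorphisms of $\p^2$.
\end{lem}
\begin{proof}
At $\lambda_0$, follow $\exp X$ by the shear $(x,y-\eta x^N)$ and call the result $G$. Then $\|\omega\|=O(\eta)$. To first order in $\eta$, the second component of $\omega(\tau,0)$ is a nonzero multiple of $\eta(\tau+1)^{-\alpha}$, where $\alpha=N-1+1/a$. By Hankel's formula, the integral of $(\tau+1)^{-\alpha}e^{\mp2\pi i\tau}$ is a nonzero multiple of $1/\Gamma(\alpha)$. So \eqref{lin} gives $b^\pm\neq0$ for small $\eta\neq0$. By \eqref{norm}, the same holds for every map that satisfies \eqref{jet} and is close to $G$ on $2\B$.

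For the polynomial family, take a Taylor polynomial of $G$ of high degree $d-1$ and add a small multiple of $(x^d,y^d)$. Then replace the terms of degree less than $N$ by those of $\exp X$ at the parameter $\lambda$.

For the other family, approximate $G$ by an automorphism, using Theorem~\ref{AL}(2). We correct its jet by composing with an affine map and then, degree by degree, with flows of complete homogeneous fields, using Theorem~\ref{AL}(1). The corrections are small and depend analytically on $\lambda$.

Both families, and the coordinates $(\tau,v)$, extend holomorphically to complex $\Lambda$. Hence $b^\pm$ are analytic.
\end{proof}

For the rest of the paper, $F_\lambda$ is either of these families.

\section{Fatou Coordinates}
Fix an itinerary. To a point $(t,S)$ and the vertex $m$ of flight $n$, where $0\leq m\leq M_n$, we attach the values
\begin{equation}\label{coord}
\tau=\tau_n(m)+t-(c_{n-1}+m\kappa^{n+1})S,\qquad T=\kappa T_n+m\mu+\kappa^{n+1}S .
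\end{equation}
Consecutive pairs are related by \eqref{step} and \eqref{turn}. Choose integers $j_n$ such that $(\tau_n+j_n)/(\kappa T_n)$ has real part in $(\frac13,\frac23)$. Then $j_n\asymp\Lambda^{2n}$. In flight $n$ we let $R$ be a power of $2$ with $R\asymp\Lambda^{n/200}$. We first check that true trajectories of $X$ follow the itinerary.

\begin{lem}\label{flow}
Let $n$ be large, and let flight $n$ be clear or special. Consider the set
$$|S|\leq n^5,\qquad|\im t|\leq n^5,\qquad j_n-n^5\leq\re t\leq j_{n+1}+n^5,$$
and remove the points for which $|\tau|<R/2$ at the special vertex, if there is one. On this set there is a holomorphic map $\Gamma$ into $\B$ whose coordinates at the successive vertices are given by \eqref{coord}, each vertex being used while $|\re(\tau/T)|\leq\frac34$. In particular $\partial_t\Gamma=X\circ\Gamma$. Along $\Gamma$,
$$w=O(1),\qquad |x|\asymp\frac1{\min\{|\tau|,|T|\}}\lesssim\frac1R,\qquad |u|\gtrsim\Lambda^{-n},\qquad |w|\geq e^{-C\psi M_n},$$
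where $C$ is absolute. There is a constant $w_0>0$ such that $|x|\leq9\Lambda^2/M_n$ wherever $|w|\leq2w_0$.
\end{lem}
\begin{proof}
By \eqref{size}, $\im(\kappa T_n)=-\Lambda\im T_n+O(1)$, while $|\im\tau_n|\leq2\im T_n+O(1)$. So $\im\tau_n(1)\gtrsim\Lambda^n$. The function $\im\tau_n(m)$ is concave, with slope of modulus $\asymp\Lambda^n$ at $m_n$. Hence, except at a special vertex, $\im\tau\gtrsim\Lambda^{n/2}$ for $1\leq m<M_n$ and $-\im\tau\gtrsim\Lambda^{n/2}$ for $m=M_n$. Throughout the flight $|T|\geq M_n/(2\Lambda^2)$, and $\arg T$ and $\im\tau/|T|^2$ are bounded by absolute multiples of $\psi$.

Consider the lines traced by $\tau/T$ as $\re t$ increases. They stay in the upper half-plane until the vertex $M_n-1$. In the coordinate of that vertex, the line passes above $0$ and below $1$. Up to factors close to $1$, its slope is $-\psi/\Lambda^2$, while the sides $[0,P]$ and $[1,P]$ have slopes $-\psi/\Lambda$ and $-\psi$. So the line enters $\Delta$ through $(0,1)$ and leaves through $[1,P]$, at a definite distance from $P$. After the turn it starts from $[0,P]$ with slope close to $\psi$, and it enters the upper half-plane at a point of $(0,3/\Lambda)$. At a special vertex this description holds up to an error $o(|\tau/T|)$, since $|\tau|\geq R/2$.

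It follows that $w$, $u^a$, $H_1$ and $h$ continue analytically to the disc of radius $\delta_1|\tau/T|$ about $\tau/T$, for a constant $\delta_1>0$, and that $w$ is bounded there. When $|\tau/T|\geq2$ we can take $\delta_1=\frac12$. On these discs $h=O(|\sigma|^\nu)$ for bounded $\sigma$, while $h=\frac12\mu\sigma^2+O(\sigma)$ and $H_1=\sigma+O(1)$ for large $\sigma$. By Rouch\'e's theorem, if $\psi$ is small, the equation $T\sigma+h(\sigma)=\tau$ has exactly one solution in the disc. The solutions for consecutive vertices agree by uniqueness. We let $\Gamma$ be the point with $w=w(\sigma)$ and $x=u^{-a}(T+\mu H_1)^{-1}$.

For bounded $\sigma$ we have $|u^a|\asymp|\sigma|$ and $|u|\asymp|\sigma|^\nu$. For large $\sigma$ we have $|w|\asymp e^{-2\pi\im\sigma}$, $|u^a|\geq\frac12$ and $|\mu H_1|\leq|T|/2$. This gives the estimates.
\end{proof}

In the middle of a flight, $w$ is much smaller than the error in \eqref{jet}. We deal with this by measuring $w$ from a curve that is almost invariant. Let $(F^x,F^w)$ denote $F$ in the coordinates $(x,w)$.

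\begin{lem}\label{slow}
For small $r>0$ there is a holomorphic function $\varphi=O(r^{N-2})$ on a neighborhood of $\{|x|\leq r\}$ such that, for $|x|\leq r$,
$$\big|F^w(x,\varphi(x))-\varphi\big(F^x(x,\varphi(x))\big)\big|\leq e^{-1/(100r)}.$$
\end{lem}
\begin{proof}
By \eqref{xw},
$$F^x=x-\mu x^3+O(x^4,x^2w),\qquad F^w=w+2\pi ixw+O(x^2w,xw^2,x^{N-1}).$$
Let $\varphi_0:=0$, let $\varrho_k$ be the difference in the statement for $\varphi=\varphi_k$, and put $\xi_k:=-\varrho_k/(2\pi ix)$ and $\varphi_{k+1}:=\varphi_k+\xi_k$. Note that $\varrho_k(0)=0$. Let $\|\cdot\|_k$ be the supremum over $|x|\leq2r-100kr^2$, for $k\leq1/(100r)$. Then $\|\varrho_0\|_0=O(r^{N-1})$ and $\|\xi_k\|_k\leq\|\varrho_k\|_k/(2\pi r)$. As long as $\varphi_k$ and $\xi_k$ are $O(r^{N-2})$, we have
$$\varrho_{k+1}(x)=\xi_k(x)-\xi_k\big(F^x(x,\varphi_{k+1}(x))\big)+O(r^2)\|\xi_k\|_k$$
and $|F^x(x,\varphi_{k+1}(x))-x|\leq24r^3$. By the Cauchy estimates,
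$$\|\varrho_{k+1}\|_{k+1}\leq\left(\frac{24r^3}{50r^2}+O(r^2)\right)\frac{\|\varrho_k\|_k}{2\pi r}\leq\frac13\|\varrho_k\|_k .$$
So the induction continues, and we stop at $k=\lfloor1/(100r)\rfloor$.
\end{proof}

Let $\Phi_n(p):=\Gamma(p+j_n)$ for $|p|\leq n^4$. This map is injective, because $\sigma$ stays in a small disc inside $\Pi$. Define the shears
$$s^\pm_{c,\eps}(t,S):=(t,S)+\eps e^{\pm2\pi i(t-cS)}\,(c,1).$$
They preserve $t-cS$, so they are automorphisms of $\C^2$, and they commute with $p\mapsto p+1$.

Suppose that flight $n$ is special. Let $T^0$ be the value of $T$ at the special vertex for $S=0$, and let $v^0$ be the corresponding value of $v$ in $\mathcal V^\pm$. The \emph{strength} of the flight is
\begin{equation}\label{strength}
\eps_n:=Z_ne^{\pm2\pi i\tau_n^\pm},\qquad\text{where }Z_n:=-a\,b^\pm\kappa^{-n-1}\frac{T^0}{v^0},\qquad |Z_n|\asymp\Lambda^{(2+\nu)n}.
\end{equation}

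\begin{rem}\label{tune}
The number $Z_n$ depends on $\beta$ only through $b^\pm$. By the last part of Lemma~\ref{steer} and by Remark~\ref{mod}, at each index $n=n_i$ of a modification we can prescribe the strength, up to a factor $1+O(\Lambda^{-n/2})$, to be any number with $e^{-n^3}\leq|\eps|\leq n$.
\end{rem}

\begin{prop}\label{trans}
Let $n$ be large and let $p=(t,S)$ satisfy $|p|\leq n^3$. In each of the following cases,
$$F^{j_{n+1}-j_n}(\Phi_n(p))=\Phi_{n+1}(g_n(p))$$
with $g_n$ holomorphic, and the intermediate points of the orbit are $O(1/n)$.
\begin{enumerate}
\item If flight $n$ is clear, then $g_n(p)=p+O(\Lambda^{-n})$.
\item If flight $n$ is special and $|\eps_ne^{\pm2\pi i(t-c_nS)}|\leq n^3$, then $g_n(p)=s^\pm_{c_n,\eps_n}(p)+O(\Lambda^{-n/300})$.
\end{enumerate}
In a special flight, with or without the bound in (2), the orbit is $\Gamma(p+j+O(\Lambda^{-n}))$, $j\geq j_n$, until $\re\tau$ reaches $-R$ at the special vertex.
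\end{prop}
\begin{proof}
At a point of $\Gamma$, formulas \eqref{tauT} and \eqref{coord} define a local inverse $(t,S)$ of $\Gamma$. It is holomorphic and $O(\Lambda^{2n})$ on a polydisc in $(x,w)$ whose radii are fixed small multiples of $|x|$ and $\min\{|w|,|u|\}$. A displacement of size $\delta'$ relative to these radii therefore changes $(t,S)$ by $O(\Lambda^{2n}\delta')$.

Where $|w|\geq w_0/2$, the maps $F$ and $\exp X$ differ by a displacement of relative size $O(\Lambda^nR^{1-N})$. Where $|w|\leq w_0$, we apply Lemma~\ref{slow} with $r=10\Lambda^2/M_n$ and compare $\Gamma$ with $(x,\tilde w)$, where $\tilde w:=w-\varphi(x)$. Switching between $w$ and $\tilde w$ at $|w|\approx w_0$ is a displacement of relative size $O(r^{N-2})$. The expression of $F$ in $(x,\tilde w)$ differs from that of $\exp X$ in $(x,w)$ by $O(r^N)$ in the first component and by $O(r^{N-2})$ in the second. The second difference is at most $e^{-1/(100r)}$ at $\tilde w=0$, so it is $O(e^{-1/(100r)}+r^{N-2}|\tilde w|)$. If $\psi$ is small, Lemma~\ref{flow} gives $|\tilde w|\geq e^{-1/(200r)}$. The relative size is then again $O(r^{N-2})$.

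Thus each application of $F$ sends $(t,S)$ to $(t+1,S)+O(\Lambda^{3n}R^{1-N})$. There are $O(\Lambda^{2n})$ steps, so by induction the total error is $O(\Lambda^{5n}R^{1-N})=O(\Lambda^{-n})$. This proves (1) and the last assertion.

For (2) it remains to cross the window $|\re\tau|\leq R$ at the special vertex. There $\tau\equiv\tau_n^\pm+t-c_nS+O(n^3\Lambda^{-n})\pmod\Z$. By the hypothesis and \eqref{strength}, $|\theta|\lesssim n^3/|Z_n|$, so $2n\leq\pm\im\tau\leq2n^4$. Also $|v|\asymp\Lambda^{-\nu n}$. By Lemma~\ref{vertex}, the $2R$ steps add $2R+O(\Lambda^{-n})$ to $\tau$, and add
$$\delta v=b^\pm\theta\,(1+O(R^{-1}))+O(R^{3-N})$$
to $v$. During these steps $|x|\asymp1/|\tau|\lesssim1/n$. The value of $T$ is multiplied by $(1+\delta v/v)^{-a}$, and $T/v=(T^0/v^0)(1+O(\Lambda^{-n}))$. By \eqref{coord}, $S$ increases by
$$\delta S=Z_n\theta\,(1+O(R^{-1}))+O(\Lambda^{-n})=\eps_ne^{\pm2\pi i(t-c_nS)}+O(n^3R^{-1}),$$
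and $t$ increases by $2R+c_n\delta S+O(n^3\Lambda^{-n})$. The rest of the flight is treated as before.
\end{proof}

Now let the itinerary be safe. Let $U$ be the set of $p\in\C^2$ for which there is a point $q$, with forward orbit in $\B$, such that $F^{j_n}(q)=\Phi_n(p_n)$ for large $n$ and $p_n\to p$. By the proof above, this condition does not depend on the choice of the $j_n$.

\begin{prop}\label{Psi}
The point $q=:\Psi(p)$ is unique. The set $U$ is open, $U+1\subset U$, and every compact $K\subset\C^2$ satisfies $K+j\subset U$ for large $j$. The map $\Psi:U\to\B$ is holomorphic and injective, and
$$F\circ\Psi(p)=\Psi(p+1),\qquad \Psi(p+j)=O(1/\log j)$$
locally uniformly in $p$. A point whose forward orbit lies in $\B$ and meets $\Psi(U)$ belongs to $\Psi(U)$.
\end{prop}
\begin{proof}
By Proposition~\ref{trans}(1) and the Cauchy estimates, $g_n=\Id+O(\Lambda^{-n})$ in the $C^1$ norm on any fixed ball. So on a given ball, for large $k$, the maps $(g_n\circ\cdots\circ g_k)^{-1}$ converge to an injective map $G_k=\Id+O(\Lambda^{-k})$. The condition $p_n\to p$ means that $F^{j_k}(q)=\Phi_k(G_k(p))$ for large $k$. This determines $q$, as $F$ is injective on $\B$. Since $F(\Phi_n(p))=\Phi_n(p+1+O(\Lambda^{-n}))$, a point $q$ with orbit in $\B$ corresponds to $p$ if and only if $F(q)$ corresponds to $p+1$. Hence $\Psi(p+j_k)=\Phi_k(G_k(p))$. All the assertions follow from this formula and from $\log j_n\asymp n$.
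\end{proof}

To keep track of the rate of convergence, we compare such maps in the seminorms
$$\|\Psi\|_K:=\sup_{p\in K,\ j\geq0}\sqrt{\log(j+2)}\;|\Psi(p+j)|.$$
By Proposition~\ref{Psi}, $\|\Psi\circ g-\Psi\|_K$ is small if $g$ commutes with $p\mapsto p+1$ and is close to the identity on the compact set $K\subset U$. Primes will denote the objects attached to an itinerary $(\lambda',M')$, and $F'$ will mean $F_{\lambda'}$.

\begin{lem}\label{cont}
Consider a sequence of modifications $(\lambda',M')$ of a safe itinerary, with $n_1\to\infty$ and $\sum_i|\eps_{n_i}|$ bounded. Let $s_1,\ldots,s_\ell$ be the shears of their special flights $n_1,\ldots,n_\ell$, and let $\Theta_i:=s_i^{-1}\circ\cdots\circ s_\ell^{-1}$.
\begin{enumerate}
\item Let $K$ be compact. Suppose that the sets $\Theta_i(K)$ are uniformly bounded and that $\Theta_1(K)$ stays in a compact subset of $U$. Then eventually $K\subset U'$, and $\|\Psi'-\Psi\circ\Theta_1\|_K\to0$.
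\item For $p\in U$ there are points $q'\to\Psi(p)$ with $F'^{\,j'_{n_1}}(q')=\Phi'_{n_1}(p)$.
\end{enumerate}
\end{lem}
\begin{proof}
On a fixed ball, the Lipschitz constants of the $s_i^{-1}$ have bounded product. By Proposition~\ref{trans}, $G_k'=\Theta_1+O(\Lambda^{-k})+o(1)$ on $K$ for each large fixed $k$. For fixed $k$ we may take $j_k'=j_k$, and then $\Phi_k'\to\Phi_k$ and $g_k'\to g_k$. Fix a large $k_0$ and write $G'_{k_0}=(g'_{k-1}\circ\cdots\circ g'_{k_0})^{-1}\circ G_k'$. Since $k$ is arbitrary, $G_{k_0}'-G_{k_0}\circ\Theta_1\to0$ on $K$. So $\Psi'-\Psi\circ\Theta_1\to0$ on $K+j_{k_0}$. Applying $F'$ or its local inverse a fixed number of times gives the same on $K+j$ for each $j\geq0$. For large $j$, both maps are uniformly $O(1/\log j)$ on $K+j$ by Proposition~\ref{trans}. This proves (1). The proof of (2) is the same, using only the flights before $n_1$.
\end{proof}

\section{Expelling a Point}
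For a circle in $\C$, let $\mathcal G$ be the group generated by the shears $s^\pm_{c,\eps}$ with $c$ on the circle and $\eps\in\C$.

\begin{lem}\label{move}
Let $L\subset\C^*\times\C$ be compact and holomorphically convex, let $K\subset\varpi^{-1}(L)$ be compact, and let $p,p'\notin\varpi^{-1}(L)$. Then there are $g\in\mathcal G$ arbitrarily close to the identity on $K$ with $g(p')$ arbitrarily close to $p$.
\end{lem}
\begin{proof}
The shears are the flows of the Hamiltonians $e^{\pm2\pi i(t-cS)}$ for the form $dt\wedge dS$. Cauchy's formula in $c$ shows that the closed span of these functions contains $e^{\pm2\pi it}S^k$ for all $k\geq0$. The Poisson bracket of $e^{2\pi imt}S^{k+1}$ with $e^{\pm2\pi it}$ is a nonzero multiple of $e^{2\pi i(m\pm1)t}S^k$. By Theorem~\ref{AL}(3), $\mathcal G$ therefore approximates the flow of every entire Hamiltonian of period $1$ in $t$.

Let $z\notin L$. The set $L\cup\{z\}$ is holomorphically convex. By the Oka--Weil theorem, there are such Hamiltonians that are close to $0$ on a fixed neighborhood of $L$ and close to a given linear function of $(t,S)$ on a fixed neighborhood of $z$. Thus $\mathcal G$ approximates maps that are the identity near $K$ and any small translation near a lift of $z$.

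The complement of $L$ has no relatively compact component, by the maximum principle. It is therefore connected, since $\C^*\times\C$ has one end. It also contains a loop that generates the fundamental group of $\C^*\times\C$. So $p'$ can be joined to $p$ outside $\varpi^{-1}(L)$, and we compose finitely many of the maps above along such a path.
\end{proof}

\begin{lem}\label{realize}
Let $(\lambda,M)$ be safe, let $\mathcal G$ be the group of its circle, and let $g\in\mathcal G$. There is a sequence of safe itineraries, whose parameters and circles tend to those of $(\lambda,M)$, such that each compact $K\subset g^{-1}(U)$ eventually lies in $U'$ and $\|\Psi'-\Psi\circ g\|_K\to0$.
\end{lem}
\begin{proof}
Suppose that $g=s^\pm_{c,\eps}$ with $\eps\neq0$. Choose $n\to\infty$ with $c_n\to c$, and make flight $n$ special with strength tending to $-\eps$. The claim then follows from Lemma~\ref{cont} and Remark~\ref{mod}. For $g=g_1\circ s^\pm_{c,\eps}$ we argue by induction on the number of factors. First realize $g_1$. Then apply the previous case to the new itinerary, with a point of its circle close to $c$.
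\end{proof}

Moving a point far away in Fatou coordinates does not remove it from the basin. For that, its time lag must match the distance at which the other orbits pass a vertex, and this distance grows with $n$. We therefore make the lag grow faster than $n$, using shears that are negligible on $K$.

\begin{prop}\label{expel}
There is a constant $r_0>0$ with the following property. Let $(\lambda,M)$ be safe and let $L\subset\C^*\times\C$ be compact and holomorphically convex. Let $K\subset U\cap\varpi^{-1}(L)$ be compact, let $p\in U\setminus\varpi^{-1}(L)$, and let $\eta>0$. Then there are a safe itinerary $(\lambda',M')$ with $K\subset U'$, a point $q$ and an integer $j>1/\eta$ such that
$$|\lambda'-\lambda|<\eta,\qquad\|\Psi'-\Psi\|_K<\eta,\qquad|q-\Psi(p)|<\eta,\qquad|F'^{\,j}(q)|>r_0 .$$
\end{prop}
\begin{proof}
After enlarging $L$ slightly, we may assume that a compact neighborhood $K^+$ of $K$ lies in $U\cap\varpi^{-1}(L)$. Let $A\geq1000$ be large and put $A_i:=A^{i+1}$ and $p_0:=(0,A)$. Then $p_0\notin\varpi^{-1}(L)$. The sum
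$$\Sigma:=\sum_{i\geq0}A_{i+1}e^{-\rho_0A_i}$$
tends to $0$ as $A\to\infty$. So we can fix $A$ such that any composition of shears with $c=O(1)$ and $\sum|\eps|\leq2\Sigma$ moves the points of $K$ as little as we wish. By Lemma~\ref{move}, choose $g\in\mathcal G$ close to the identity on $K^+$ with $g(p_0)$ close to $p$. By Lemma~\ref{realize}, there is a nearby safe itinerary whose map $\Psi_1$ is close to $\Psi$ in $\|\cdot\|_{K^+}$ and sends $p_0$ close to $\Psi(p)$. We now modify this itinerary.

Put $c^{(0)}:=0$. Suppose that $n_1,\ldots,n_i$ and $c^{(1)},\ldots,c^{(i)}$ have been chosen, and let
$$p_i=(t_i,S_i):=\sum_{k=0}^iA_k\,(c^{(k)},1).$$
By \eqref{cn}, the indices $n$ with $|\im(c_n-c^{(i)})|\geq\rho_0/2$ have bounded gaps. Let $n_{i+1}$ be one of them, in $[20n_i,21n_i]$ if $i\geq1$ and very large if $i=0$. Let $c^{(i+1)}$ be the current value of $c_{n_{i+1}}$, and put $\zeta_i:=t_i-c^{(i+1)}S_i$. Since $A$ is large, we have $|\im\zeta_i|\geq\rho_0A_i/4$, and clearly $\zeta_i=O(A_i)$. We make flight $n_{i+1}$ special, with the sign for which $\pm\im\zeta_i<0$. There are two cases.
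\begin{enumerate}
\item If $A_i<n_{i+1}^2$, we prescribe the strength $\eps:=A_{i+1}e^{\mp2\pi i\zeta_i}$ and continue. This is allowed by Remark~\ref{tune}. We have $|\eps|\leq A_{i+1}e^{-\rho_0A_i}$ and $s^\pm_{c^{(i+1)},\eps}(p_i)=p_{i+1}$.
\item If $A_i\geq n_{i+1}^2$, we prescribe $\tau^*:=-\zeta_i\pm i(d_0+2)$, put $\ell:=i+1$ and stop.
\end{enumerate}
Since $n_{i+1}\leq21^in_1$ and $A>2\cdot21^2$, the process stops with $\ell=O(\log n_1)$. For $1\leq i<\ell$ we have $A_i<An_i^2$. So in the last step $\pm\im\tau^*\asymp n_\ell^2$, which is allowed in Lemma~\ref{steer}, and the last strength tends to $0$ as $n_1\to\infty$. The moduli of the strengths thus add up to less than $2\Sigma$. By Lemma~\ref{cont}(1), the first two inequalities hold for large $n_1$.

Let $q$ be the point given by Lemma~\ref{cont}(2) for $p_0$. It satisfies the third inequality. We follow its orbit by Proposition~\ref{trans}, whose hypotheses hold near the points $p_i$ because $A_i<An_i^2$. The errors from that proposition and from Remarks~\ref{mod} and~\ref{tune} add up to $O(\Lambda^{-n_1/400})$. The $i$-th shear has Lipschitz constant $O(A_i)$ near $p_{i-1}$, and the product of these constants is $\exp O(\log^2n_1)$. Hence the orbit starts flight $n_\ell$ at $\Phi'_{n_\ell}(p_{\ell-1}+o(1))$ as $n_1\to\infty$.

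At the special vertex of this flight, the orbit therefore reaches $\re\tau=-R+O(1)$ with $\pm\im\tau=d_0+2+o(1)$ and $|v|\leq R^{-2}$. While $\re\tau\leq1$, the sum of the terms $\omega$ along the orbit is $O(\delta|\tau|^{3-N})$, so the orbit stays in $\mathcal V^\pm$. It reaches a point with $|\tau|\leq d_0+4$, and there $|x|\asymp1/|\tau|$ exceeds a constant $r_0$.
\end{proof}

\section{Prescribed Basins}
\begin{proof}[Proof of Theorems A and B]
Let $D$ be a model domain. Let $(B_m)$ list the balls with rational center and radius whose closures lie in $\B\setminus\{0\}$, each ball infinitely often. Say that a ball is \emph{marked at time $j$} for a map $F$ if it contains a point $q$ with $|F^j(q)|>1/\log\log j$. This is an open condition on $\lambda$.

We construct safe itineraries with parameters $\lambda_m$, maps $F_m$ and $\Psi_m:U_m\to\B$, starting from any safe itinerary. At stage $m$ we choose a compact set $K_m\subset U_m\cap D$. Its interior contains $K_{m-1}$ and an integer translate of the $m$-th set in a fixed exhaustion of $D$. We also choose a holomorphically convex compact set $L_m$ with $\varpi(K_m)\subset L_m\subset\varpi(D)$. The later changes of $\lambda$, and of $\Psi$ in $\|\cdot\|_{K_m}$, will be summable and so small that they preserve the finitely many open conditions arranged up to this stage. These include that $\Psi_m$ has nonzero Jacobian on $K_{m-1}$, and that it maps $\bigcup_{j\geq0}(K_m+j)$ into a compact subset of $\B$.

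Let $E:=\Psi_m^{-1}(B_m)$. We use the first of the following cases that applies. The itinerary is changed only in case (3).
\begin{enumerate}
\item \emph{Some point of $B_m$ has an iterate under $F_m$ outside $\frac12\overline\B$.} We preserve this property.
\item \emph{$E$ is empty.} We do nothing.
\item \emph{$E$ contains a point $p\notin\varpi^{-1}(L_m)$.} By Proposition~\ref{expel}, we choose the next itinerary so that $B_m$ is marked at a time $j>m$, and we preserve this.
\item \emph{$E$ is unbounded.} On $\varpi^{-1}(L_m)$ we have $\Psi_m\to0$ as $\re t\to+\infty$. So $\re t$ is unbounded below on $E$. Fix a large $J$. For arbitrarily large $j$, the set $F_m^j(B_m)$ meets the compact set $\Psi_m\big(\varpi^{-1}(L_m)\cap\{J\leq\re t\leq J+1\}\big)$, which omits the fixed point $0$. So $B_m$ is already marked at a time $j>m$, and we preserve this.
\item \emph{$E$ is bounded.} Choose $J$ with $\overline E+J\subset U_m$. Then $F_m^J$ maps $B_m\cap\Psi_m(U_m)$ into the compact set $\Psi_m(\overline E+J)$. By the last part of Proposition~\ref{Psi}, $B_m\cap\Psi_m(U_m)$ is closed in $B_m$. It is also open and not empty, so $F_m^J(\overline{B_m})\subset\Psi_m(\overline E+J)$. We include $\overline E+J$ in the interior of $K_{m+1}$, and we preserve the inclusion of $F^J(\overline{B_m})$ in the image of this interior.
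\end{enumerate}

Let $\lambda:=\lim\lambda_m$ and $F:=F_\lambda$. This parameter can be made arbitrarily close to the initial one, so such parameters are dense. The maps $\Psi_m$ converge on $V:=\bigcup_{m}\bigcup_{j\geq0}(K_m+j)$ to a map $\Psi:V\to\B$ with $F\circ\Psi(p)=\Psi(p+1)$ and $\|\Psi\|_{K_m}<\infty$. It is injective, being a limit of injective maps with nonzero Jacobian. The set $V\subset D$ is open and contains all large translates of each compact subset of $D$. Define
$$\mathcal A:=\bigcup_{j\geq0}F^{-j}(\Psi(V)),\qquad \chi(q):=\Psi^{-1}(F^j(q))-j\quad\text{for large }j.$$
The open set $\mathcal A$ is completely invariant, and $F^j=O((\log j)^{-1/2})$ locally uniformly on it. The map $\chi:\mathcal A\to D$ is holomorphic, satisfies $\chi\circ F=\chi+1$, and has the fibers stated in Theorem A. In particular $0\notin\mathcal A$.

\emph{Claim: no point of $\partial\mathcal A$ lies in the Fatou set.} Suppose that $q$ is such a point. Then $F^j\to0$ on a neighborhood of $q$. The map $F$ is proper, hence open. So we may replace $q$ by an iterate and assume that $F^j\to0$ on a ball $W$ about $q$, with all iterates of $W$ in $\frac12\B$. Since the derivative of $F^j$ at $0$ is the identity, $0\notin W$. Choose a ball $B$ from our list with $q\in B$ and $\overline B\subset W$, and consider the stages with $B_m=B$.

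Case (1) never occurs, by the choice of $W$. Case (5) never occurs, because $q\notin\mathcal A$. There are $q_1\in B$ and $J$ with $F^J(q_1)\in\Psi(V)$. For large $m$ we then have $F_m^J(q_1)\in\Psi_m(U_m)$, so $q_1\in\Psi_m(U_m)$ and case (2) does not occur. Hence $B$ is marked for $F$ at arbitrarily large times.

On the other hand, the plurisubharmonic functions $\log|F^j|/\log\log\log j$ are bounded above on $W$, and they tend to $-\infty$ uniformly near $q_1$. A sequence of subharmonic functions that is bounded above on a domain either tends to $-\infty$ locally uniformly or has a subsequence that converges in $L^1_{\mathrm{loc}}$ \cite[Theorem~3.2.12]{Ho}. So our functions are eventually less than $-1$ on $B$, and $B$ is not marked at large times. This contradiction proves the claim.

The components of $\mathcal A$ are therefore Fatou components. Since $F:\mathcal A\to\mathcal A$ is proper, it maps each of them onto a component. Fix $p\in D$. If $K\subset D$ is a connected compact set that contains $p$ and $p+1$, then $\bigcup_{j\geq J}\Psi(K+j)$ is defined and connected for large $J$. Any two of these sets meet, so they all lie in one component $\Omega$. Thus $F(\Omega)=\Omega$ and $0\in\partial\Omega$. The set $\chi(\Omega)$ is invariant under translation by $\pm1$ and contains a translate of each point of $D$. Hence $\chi(\Omega)=D$.

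For the polynomial family of Lemma~\ref{family}, this is Theorem A. For the family of automorphisms $\chi$ is injective, and we obtain Theorem B.
\end{proof}

\begin{proof}[Proof of Corollary C]
The model domain $\{|\im t|<1,\ |S|<1\}$ is biholomorphic to the bidisc. Identify the ball with $\{\im z_1>|z_2|^2\}$. An automorphism without fixed points is conjugate to one of
$$(\alpha z_1,\sqrt\alpha\,e^{i\vartheta}z_2),\qquad(z_1\pm1,e^{i\vartheta}z_2),\qquad(z_1+2iz_2+i,z_2+1),$$
where $\alpha>1$ and $\vartheta\in\R$. These maps become $(t+1,S)$ in the following coordinates:
\begin{align*}
t&=\frac{\log z_1}{\log\alpha}, & S&=z_2z_1^{-1/2}e^{-i\vartheta t}, & D&=\left\{0<\im t<\tfrac{\pi}{\log\alpha},\ |S|^2<e^{2\vartheta\im t}\sin(\log\alpha\cdot\im t)\right\},\\
t&=\pm z_1, & S&=z_2e^{-i\vartheta t}, & D&=\left\{|S|^2<\pm e^{2\vartheta\im t}\im t\right\},\\
t&=z_2, & S&=z_1-iz_2^2, & D&=\left\{\im S>2(\im t)^2\right\}.
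\end{align*}
In the first two cases $\varpi(D)$ is a logarithmically convex Reinhardt domain that is complete in $S$. It is pseudoconvex, and Laurent expansion shows that it is Runge in $\C^*\times\C$. In the third case $\varpi(D)$ is a sublevel set of a plurisubharmonic function on $\C^*\times\C$, so it is again pseudoconvex and Runge. Theorem B applies in each case.
\end{proof}

\end{document}
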